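# Hoffman's relation and finite double shuffle imply all regularized double shuffle relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two standard conjectures describe the algebraic relations among multiple zeta values. One uses the finite double shuffle relations and Hoffman's relation. The other uses the larger family of regularized double shuffle relations. We prove that the two families generate the same ideal. The theorem also holds at every cyclotomic level, once Racinet's weight-one relations are adjoined for levels at least 3. The proof bears a formal resemblance to the connected-sum argument of Seki and Yamamoto.

## 1. Introduction

### 1.1. The problem and previous results

Multiple zeta values can be multiplied as series (the stuffle product $*$) or as iterated integrals (the shuffle product $\sqcup\!\sqcup$). Comparing the two products on convergent values gives the *finite double shuffle relations*. These do not include Euler's identity $\zeta(2,1)=\zeta(3)$. There are two classical ways to enlarge them.

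1. Add *Hoffman's relation* [H1], which compares the two products when one factor is the divergent value $\zeta(1)$. Hoang Ngoc Minh, Jacob, Petitot and Oussous [MJPO] conjectured that this gives all algebraic relations. See also [W].
2. Add the *regularized double shuffle relations*, which allow arbitrary divergent factors. Ihara, Kaneko and Zagier [IKZ] conjectured that these give all relations. Racinet's structure theory [R] is built on them.

The second family contains the first. The problem is whether the first already implies the second. The best results I know of are the following.

- Given finite double shuffle, the regularized relations are equivalent to an infinite sequence of families of derivation relations [IKZ, Theorem 3]. Hoffman's relation is only the first family in this sequence.
- Computations show that a subset of the relations in (1) gives the expected dimension bound up to weight 20 [KNT].
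- The sufficiency of Hoffman's relation is still recorded as conjectural in 2026 [B, §2.5], [CCF].

We prove the implication in all weights.

### 1.2. Notation

Fix $N\ge1$. Let $H=\mathbb Q\langle x,\ e_a\ (a\in\mu_N)\rangle$, graded by word length (the *weight*), and put $y=e_1$. Ordinary multiple zeta values are the case $N=1$.

Let $H^1$ be spanned by the words that do not end in $x$. Let $H^0\subset H^1$ be spanned by those that also do not begin with $y$. Both contain the empty word. We identify
$$x^{k_1-1}e_{a_1}\cdots x^{k_r-1}e_{a_r}\quad\longleftrightarrow\quad\big((k_1,g_1),\dots,(k_r,g_r)\big),\qquad g_i=a_i/a_{i-1},\quad a_0=1 .$$
A word of $H^0$ represents the convergent series $\sum_{m_1>\dots>m_r>0}\prod_i g_i^{m_i}m_i^{-k_i}$.

The stuffle product on $H^1$ interleaves two indices, allowing entries $(k,g)$ and $(l,h)$ to merge into $(k+l,gh)$. We use the standard polynomial decompositions [IKZ, R]
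$$(H,\sqcup\!\sqcup)=H^0[x,y],\qquad (H^1,*)=H^0[y].\tag{1}$$

Put $S=(H^0,\sqcup\!\sqcup)$. Let $\operatorname{reg}:H\to S$ be the shuffle homomorphism that fixes $H^0$ and kills $x$ and $y$. Define a linear map $Z^*:H^1\to S$ by
$$\sum_w Z^*(w)\,w=\exp\Big(\sum_{m\ge2}\frac{(-1)^{m-1}}{m}\operatorname{reg}(x^{m-1}y)\,y^m\Big)\sum_w\operatorname{reg}(w)\,w .\tag{2}$$
Here $w$ runs over the words of $H^1$, and the series have coefficients in $S$.

We consider three homogeneous ideals of $S$.

- $I_{\rm H}$ is generated by the finite double shuffle relations $u*v-u\sqcup\!\sqcup v$ and Hoffman's relations $y*v-y\sqcup\!\sqcup v$, for nonempty words $u,v\in H^0$.
- $I_{\rm R}$ is generated by the regularized double shuffle relations $Z^*(u*v)-Z^*(u)\sqcup\!\sqcup Z^*(v)$, for $u,v\in H^1$. This is Racinet's formulation. For $N=1$ it is equivalent to the extended double shuffle relations of [IKZ].
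- $I_1$ is zero for $N\le2$. For $N\ge3$ it is generated by Racinet's weight-one relations
$$(N-2)(e_{\xi^k}-e_{\xi^{-k}})-(N-2k)(e_\xi-e_{\xi^{-1}}),\qquad \xi=e^{2\pi i/N},\quad 1\le k\le N/2 .$$

### 1.3. Results

**Theorem A.** *For $N=1$ and $N=2$ we have $I_{\rm H}=I_{\rm R}$. For every $N$ we have $I_{\rm H}+I_1=I_{\rm R}+I_1$.*

The main step is the corresponding statement modulo products. Let $\langle\,,\rangle$ be the pairing for which the words are orthonormal. For $f\in H$, let $f_0\in H^1$ be obtained by discarding the words that end in $x$. Call $\chi\in H^1$ *$*$-primitive* if $\langle\chi,u*v\rangle=0$ for all nonempty words $u,v\in H^1$.

**Theorem B.** *Let $\psi\in H$ be a Lie polynomial, homogeneous of weight $n\ge2$. Suppose that*
$$\langle\psi,u*v\rangle=0,\qquad\langle\psi,y*v\rangle=0\tag{3}$$
*for all nonempty words $u,v\in H^0$. Then*
$$\psi_*=\psi_0+\frac{(-1)^{n-1}}{n}\langle\psi,x^{n-1}y\rangle\,y^n$$
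*is $*$-primitive.*

Theorem A makes the two conjectures above equivalent as statements about ideals of relations. It does not prove either conjecture. I also do not claim that the two families have the same linear span before they are closed under multiplication.

### 1.4. The method

Seki and Yamamoto [SY] prove duality by joining two series with the connector
$$C(m,n)=\frac{m!\,n!}{(m+n)!}.$$
They transport one letter at a time from one side to the other, and then read off the result at the boundary.

The same connector governs regularization. Let $N=1$, let $w\in H^0$ be a nonempty word, and let $s_w(m)$ be the part of its series with $m_1=m$. The beta integral gives
$$\sum_{a\ge0}\zeta(\operatorname{reg}(y^aw))\,\alpha^a=\sum_{m\ge1}s_w(m)\,C(m,\alpha).$$
The regularization theorem compares the shuffle and stuffle expansions of this sum to all orders in $\alpha$. Hoffman's relation is the comparison at order one.

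Our argument is algebraic and bears a formal resemblance to that of [SY]. We attach a variable to each end of a word, recording $y^awy^b$ as $\alpha^a\beta^b\,w$. The known relations then become transport relations, which move a letter $y$ from one end of $w$ to the other. We apply them to the difference between the two regularizations. The hypotheses make its first two boundary coefficients vanish, and transport forces all the others to vanish.

The comparison of the shuffle and stuffle antipodes used below comes from work on the Kashiwara–Vergne problem, in particular [Sch] and [Ren]. The letter-deletion operator $\delta$ is closely related to the reduced coaction and to the weak double shuffle relations of [KM]. Those works assume stuffle relations for divergent words as well. Here we keep the error term caused by omitting them and prove that it vanishes.

## 2. Identities for Lie polynomials

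Theorem B is proved in §§2–5. Throughout, $n$ is its fixed weight.

For a letter $u$, let $\partial_u$ be the derivation of $H$ that sends $u$ to $1$ and the other letters to $0$. Let $L_u$ delete an initial $u$ and kill words that do not begin with $u$. Define $R_u$ in the same way at the right end. Left and right deletions commute in weight at least 2. For letters $u,v$,
$$\partial_uL_v=L_v\partial_u-L_vL_u,\qquad \partial_uR_v=R_v\partial_u-R_vR_u.\tag{4}$$

Let $J$ be $(-1)^{n-1}$ times reversal of words. We use this same sign in every weight. Let $\Theta$ be the algebra automorphism
$$\Theta(x)=\sum_{a\in\mu_N}e_a-x,\qquad\Theta(e_a)=e_{a^{-1}}.$$
Then $J$ and $\Theta$ are commuting involutions, and $JL_u=R_uJ$. Looking at the first letter gives
$$L_y\Theta=\Theta(L_x+L_y),\qquad (L_x+L_y)\Theta=\Theta L_y.\tag{5}$$
The same formulas hold with $R$ in place of $L$.

Define a linear operator $\delta$ on $H$ by summing the following deletions in a word:

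- delete an $x$ that is immediately followed by a letter other than $x$;
- for each adjacent pair $e_ae_a$, delete one of its two letters;
- delete an initial $y$.

On indices, $\delta$ lowers an entry $k_i\ge2$ by one or removes an entry $(1,1)$. Therefore
$$\langle\delta f,w\rangle=\langle f,y*w\rangle,\qquad\delta(fx^j)=\delta(f)x^j\qquad(f,w\in H^1).\tag{6}$$

Let $\mu$ be the sum of the contractions $e_ae_a\mapsto e_a$ minus the sum of the contractions $xx\mapsto x$. It commutes with $J$. Every $x$ in a word is followed by $x$, is followed by another letter, or is last. Hence
$$\delta=\partial_x+\mu+L_y-R_x.\tag{7}$$

**Lemma 1.** *Let $\psi$ be any Lie polynomial of weight $n\ge3$. Put*
$$D=R_y\psi-\Theta L_y\psi,\qquad Q=(L_x+L_y-R_x-R_y)\psi,\qquad U=D+\Theta Q.$$
*Then $Q=(1-J)\delta\psi$, and*
$$(\partial_y+L_y+R_y)\Theta Q=0,\tag{8}$$
$$(\partial_y+R_y)U=L_x\Theta Q,\tag{9}$$
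$$L_yU-R_yJU=\partial_x\Theta Q.\tag{10}$$

*Proof.* Put $\varphi=\Theta\psi$ and $\eta=\psi-\varphi$. All three of $\psi,\varphi,\eta$ are Lie polynomials of weight $n$. They are therefore fixed by $J$ and killed by $\partial_x$ and $\partial_y$.

By (7),
$$\delta\psi=(\mu+L_y-R_x)\psi,\qquad J\delta\psi=(\mu+R_y-L_x)\psi.$$
Subtracting gives the first assertion.

By (5),
$$\Theta Q=(L_y-R_y)\varphi,\qquad U=R_y\eta-L_x\varphi,\qquad JU=L_y\eta-R_x\varphi.$$
Now apply (4). First,
$$\partial_y\Theta Q=(R_y^2-L_y^2)\varphi=-(L_y+R_y)\Theta Q,$$
which is (8). Next, $(\partial_y+R_y)R_y\eta=0$, so
$$(\partial_y+R_y)U=L_xL_y\varphi-R_yL_x\varphi=L_x\Theta Q,$$
which is (9). Finally,
$$L_yU-R_yJU=-L_yL_x\varphi+R_yR_x\varphi=\partial_x\Theta Q,$$
which is (10). ∎

## 3. The difference between the two regularizations

For homogeneous $f\in H^1$, put
$$\widehat f=\sum_{j\ge0}\frac{(-1)^j}{j!}(\partial_x^jf)\,x^j.$$
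If $\partial_x\psi=0$, then $\psi=\widehat{\psi_0}$. Indeed, write $\psi=\sum_j\psi_jx^j$ with $\psi_j\in H^1$. The equation $\partial_x\psi=0$ says that $(j+1)\psi_{j+1}=-\partial_x\psi_j$.

**Lemma 2.** *If $\chi\in H^1$ is $*$-primitive of weight $n\ge2$, then*
$$(1-\Theta J)R_y\chi=0,\qquad\delta\widehat\chi=(-1)^{n-1}\langle\chi,x^{n-1}y\rangle\,x^{n-1}.$$

*Proof.* The stuffle antipode sends an index of length $r$ to $(-1)^r$ times the sum of all indices obtained from its reverse by merging adjacent entries [H2]. On a nonempty word, the antipode is congruent to minus the identity modulo products.

Apply this to a word $wy$. Reversing the index reverses $w$ and replaces each $e_a$ by $e_{a^{-1}}$. Merging two adjacent entries replaces the $e$-letter between them by $x$. Since $w$ has $r-1$ letters other than $x$, we obtain
$$\langle R_y\chi,w\rangle=\langle R_y\chi,\sigma(\overleftarrow w)\rangle,$$
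where $\sigma$ is the substitution $x\mapsto x$, $e_a\mapsto-e_{a^{-1}}-x$. On letters, the transpose of $\sigma$ is $-\Theta$. As $R_y\chi$ has weight $n-1$, this proves $R_y\chi=\Theta JR_y\chi$.

The transpose of $\partial_x$ on $H^1$ acts on each entry of an index by $(k,g)\mapsto k\cdot(k+1,g)$. This is a derivation for $*$, because the coefficient $k$ is additive under merging. Hence each $\partial_x^j\chi$ is $*$-primitive.

By (6), $\delta\partial_x^j\chi=0$ whenever $n-j\ge2$. Only the term $j=n-1$ of $\delta\widehat\chi$ survives, and it has the stated value. ∎

The following familiar depth-two argument uses only (3).

**Lemma 3.** *Under the hypotheses of Theorem B, if $n\ge4$ is even, then $\gamma:=\langle\psi,x^{n-1}y\rangle$ is zero.*

*Proof.* Consider the part of $\psi$ that has exactly two letters $y$ and all other letters $x$. It is a combination of brackets $[\operatorname{ad}_x^iy,\operatorname{ad}_x^jy]$. Hence
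$$\sum_{k+l=n}\langle\psi,x^{k-1}yx^{l-1}y\rangle\,s^{k-1}t^{l-1}=G(s-t,t)$$
for an antisymmetric homogeneous polynomial $G$ of even degree $n-2$.

Every product $x^{k-1}y*x^{l-1}y$ with $k+l=n$ is covered by (3). Thus
$$G(s-t,t)+G(t-s,s)+\gamma\sum_{k+l=n}s^{k-1}t^{l-1}=0.$$
Evenness and antisymmetry give $G(-1,1)=0$. Taking $(s,t)=(1,0)$ therefore gives $G(1,0)=-\gamma$, so $G(0,1)=\gamma$. Taking $s=t=1$ then gives $(n+1)\gamma=0$. ∎

Assume from now on that $\psi$ satisfies the hypotheses of Theorem B. By (1) and the first condition in (3), there is a unique $*$-primitive $\chi\in H^1$ of weight $n$ that agrees with $\psi$ on $H^0$. Put
$$\Delta=\psi-\widehat\chi=\widehat{\psi_0-\chi}.$$
We must show that $\Delta$ is a multiple of $y^n$.

**Proposition 4.** *We have $\Delta\in y^2H$. If $n\ge3$, then the elements $D,Q$ of Lemma 1 satisfy*
$$D=(1-\Theta J)R_y\Delta,\qquad Q=(1-J)\delta\Delta.\tag{11}$$

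*Proof.* The difference $\psi_0-\chi$ vanishes on $H^0$. If $v\in H^0$ is a nonempty word, then $y*v-yv\in H^0$. Both $\psi_0$ and $\chi$ vanish on $y*v$, so their difference vanishes on $yv$.

Every remaining word of $H^1$ of weight $n$ begins with $y^2$. Since $\partial_x$ preserves $y^2H$, we get $\Delta\in y^2H$.

Because $J\psi=\psi$, we have $D=(1-\Theta J)R_y\psi$. Also $R_y\widehat\chi=R_y\chi$. Lemma 2 now gives the first formula in (11).

For the second, Lemmas 1 and 2 give
$$Q=(1-J)\delta\Delta+(-1)^{n-1}\gamma\,(1-J)x^{n-1}.$$
The last term vanishes for odd $n$ because $Jx^{n-1}=x^{n-1}$. It vanishes for even $n$ by Lemma 3. ∎

Substituting (11) into (8)–(10) gives equations in $\Delta$ alone. We solve them next.

## 4. Connected series and transport

Call a nonempty word a *core* if it neither begins nor ends with $y$. Every word that is not a power of $y$ has a unique expression $y^awy^b$ with $w$ a core.

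Let $\mathcal F^k$ be spanned by the words $y^awy^b$ with $a+b\ge k$, together with all powers of $y$. Let $\mathcal C$ be the span of the cores. Define the *connected series* of an element of $H$ by the linear rule
$$y^awy^b\longmapsto\alpha^a\beta^b\,w,\qquad y^m\longmapsto0.$$
It identifies $\mathcal F^k/\mathcal F^{k+1}$ with the homogeneous polynomials of degree $k$ in $\alpha,\beta$ with coefficients in $\mathcal C$.

On polynomials, put
$$\partial=\frac{\partial}{\partial\alpha}+\frac{\partial}{\partial\beta},\qquad r_\alpha g=\frac{g-g(0,\beta)}{\alpha},\qquad r_\beta g=\frac{g-g(\alpha,0)}{\beta}.$$

Deleting a letter from the core never decreases $a+b$. This gives the following two rules.

- The operators $\partial_x$ and $L_x$ preserve every $\mathcal F^k$.
- The operators $\partial_y,L_y,R_y,\delta$ map $\mathcal F^k$ into $\mathcal F^{k-1}$. On the graded quotients they induce, respectively,
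$$\partial,\qquad r_\alpha,\qquad r_\beta,\qquad\partial-r_\beta.\tag{12}$$

For the last entry of (12), note that $\delta$ removes a leading $y$ in $a$ ways and a trailing $y$ in $\max(b-1,0)$ ways.

Both $\Theta$ and $J$ preserve the filtration. Since $\Theta(y)=y$, the map $\Theta$ acts on the graded quotients by an involution $\Theta_0$ of $\mathcal C$, leaving $\alpha,\beta$ fixed. The map $J$ exchanges $\alpha,\beta$ and acts by an involution $J_0$ of $\mathcal C$. These two involutions commute.

Suppose, for a contradiction, that $\Delta\notin\mathbb Qy^n$. Then $n\ge3$, and there is a finite $c\ge2$ with $\Delta\in\mathcal F^c\setminus\mathcal F^{c+1}$. The leading connected series of $\Delta$ is nonzero and divisible by $\alpha^2$, by Proposition 4.

Choose a linear functional on $\mathcal C$ that does not annihilate this series and is a common eigenvector of the transposes of $\Theta_0$ and $J_0$. Let the eigenvalues be $t$ and $j$, both in $\{\pm1\}$. Applying the functional gives a nonzero homogeneous polynomial
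$$p\in\alpha^2\,\mathbb Q[\alpha,\beta]$$
of degree $c$. Write $g^*(\alpha,\beta)=j\,g(\beta,\alpha)$, and put $A=p-p^*$.

By (11), the elements $D,Q,U$ lie in $\mathcal F^{c-1}$. By (12), their images in degree $c-1$ are
$$\mathsf D=r_\beta p-t\,r_\alpha p^*,\qquad\mathsf Q=\partial A-r_\beta p+r_\alpha p^*,\qquad\mathsf U=\mathsf D+t\,\mathsf Q.\tag{13}$$
The right sides of (9) and (10) also lie in $\mathcal F^{c-1}$. Taking degree $c-2$ in (8)–(10) therefore gives the *transport relations*
$$(\partial+r_\alpha+r_\beta)\mathsf Q=0,\qquad(\partial+r_\beta)\mathsf U=0,\qquad r_\alpha\mathsf U=r_\beta\mathsf U^*.\tag{14}$$

## 5. Solving the transport relations

**Lemma 5.** *Let $c\ge2$ and $t,j\in\{\pm1\}$. A homogeneous polynomial $p$ of degree $c$ that is divisible by $\alpha^2$ and satisfies (13)–(14) is zero.*

*Proof.* For a homogeneous polynomial $g$, write $g_a$ for the coefficient of its monomial of $\alpha$-degree $a$. Thus $p_0=p_1=0$. We use two elementary facts:

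- a homogeneous polynomial of positive degree is determined by its images under $r_\alpha$ and $r_\beta$;
- a homogeneous polynomial killed by $\partial$ is a multiple of a power of $\beta-\alpha$.

**Step 1: the form of $\mathsf U$.** Define $F$ of degree $c$ by $F_a=\mathsf U_a$ for $a<c$ and $F_c=\mathsf U^*_{c-1}$. The third relation in (14) gives
$$r_\beta F=\mathsf U,\qquad r_\alpha F=\mathsf U^*.$$
The polynomial $F^*$ satisfies the same two equations, so $F^*=F$.

A check on monomials shows that $r_\beta\partial=(\partial+r_\beta)r_\beta$. The second relation in (14) therefore gives $r_\beta\partial F=0$. Applying $*$ gives $r_\alpha\partial F=0$. Since $c-1\ge1$, we obtain $\partial F=0$. Hence
$$F=\lambda(\beta-\alpha)^c,\qquad\text{where }\lambda=0\text{ or }j=(-1)^c.\tag{15}$$

**Step 2: the case $t=1$.** Here $\mathsf U=\partial A$, so $\mathsf U^*=-\mathsf U$. Thus $(r_\alpha+r_\beta)F=0$. The coefficient of $\alpha^0$ in this equation is $F_1+F_0=(1-c)\lambda$. Hence $\lambda=0$ and $\partial A=0$. Since $A^*=-A$,
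$$A=\kappa(\beta-\alpha)^c,\qquad\text{where }\kappa=0\text{ or }j=-(-1)^c.$$

The first relation in (14) reads
$$(a+2)\mathsf Q_{a+1}+(c-a)\mathsf Q_a=0\qquad(0\le a\le c-2).$$
Its solutions are $\mathsf Q_a=\kappa'(-1)^a\binom{c+1}{a+1}$. They satisfy $\mathsf Q^*=j(-1)^{c-1}\mathsf Q$. But (13) shows that $\mathsf Q^*=-\mathsf Q$, so $\kappa'=0$ or $j=(-1)^c$. In particular, $\kappa\kappa'=0$.

Since $\partial A=0$, (13) also gives
$$\mathsf Q_a=p_{a+1}-p_a-A_{a+1}\qquad(0\le a\le c-1).$$
At $a=0$, the boundary conditions $p_0=p_1=0$ give $(c+1)\kappa'=c\kappa$. Therefore $\kappa=\kappa'=0$. We are left with $p_{a+1}=p_a$ for all $a<c$, and so $p=0$.

**Step 3: the case $t=-1$.** Here $\mathsf U=2r_\beta p-\partial A$. Put $B=\partial A$ and $q=2p-F$. Then $r_\beta q=B$ and $B^*=-B$, so
$$q=\beta B+q_c\alpha^c,\qquad q^*=-\alpha B+jq_c\beta^c.$$
Since $F^*=F$, subtraction gives
$$2A=(\alpha+\beta)B+q_c(\alpha^c-j\beta^c).$$
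Apply $\partial$ and cancel $2B$ from both sides:
$$(\alpha+\beta)\,\partial B=-c\,q_c\,(\alpha^{c-1}-j\beta^{c-1}).\tag{16}$$

The boundary conditions give $B_0=-\lambda$ and $B_1=c\lambda$. The coefficient of $\alpha^0$ in $\partial B$ is therefore $B_1+(c-1)B_0=\lambda$. Evaluating (16) at $(\alpha,\beta)=(0,1)$ and at $(1,-1)$ gives
$$\lambda=c\,j\,q_c,\qquad q_c\big(1+j(-1)^c\big)=0.$$
If $\lambda\ne0$, then (15) and the second equation force $q_c=0$, contradicting the first equation. Hence $\lambda=q_c=0$.

Now (16) says that $\partial B=0$. Since $B_0=0$, it follows that $B=0$. Thus $q=0$, and finally $p=0$. ∎

**Proof of Theorem B.** Lemma 5 contradicts the choice of $p$ in §4. Hence $\Delta\in\mathbb Qy^n$, and so $\psi_0-\chi\in\mathbb Qy^n$.

The coefficient of $y^n$ in the Lie polynomial $\psi$ is zero. By Newton's identity, $y^n$ is congruent to $\frac{(-1)^{n-1}}n\,x^{n-1}y$ modulo stuffle products. Therefore
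$$\langle\chi,y^n\rangle=\frac{(-1)^{n-1}}n\langle\psi,x^{n-1}y\rangle.$$
Thus $\chi=\psi_*$, and $\psi_*$ is $*$-primitive. ∎

**Remark.** The boundary condition $p_1=0$, supplied by Hoffman's relation, is needed. For $N=1$, the Lie polynomial $\psi=[[x,y],y]$ satisfies the finite double shuffle conditions, since there are none in weight 3. It has $\Delta=yyx-yxy$. The polynomial $p=\alpha^2-\alpha\beta$ is a nonzero solution of (14) with $t=-1$ and $j=1$.

## 6. From Lie polynomials to ideals

We use the following published theorem.

**Racinet's theorem** [R, Théorème I]. *The scheme $\operatorname{Spec}S/(I_{\rm R}+I_1)$ is a trivial torsor over the affine line under a pro-unipotent group $\mathrm{DMR}_0$ defined over $\mathbb Q$. In particular, $S/(I_{\rm R}+I_1)$ is a polynomial algebra over $\mathbb Q$.*

**Proof of Theorem A.** *The inclusion $I_{\rm H}\subset I_{\rm R}$.* The exponential in (2) is $1+O(y^2)$. Hence $Z^*$ agrees with $\operatorname{reg}$ on $H^0$ and on $yH^0$, and $Z^*(y)=0$. For nonempty words $u,v\in H^0$, it follows that
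$$u*v-u\sqcup\!\sqcup v\in I_{\rm R},\qquad y*v-y\sqcup\!\sqcup v=\operatorname{reg}(y*v)=Z^*(y*v)\in I_{\rm R}.$$

*Equality modulo products.* Let $S_+$ be the ideal of positive weight. We claim that
$$I_{\rm H}+S_+^2=I_{\rm R}+S_+^2.\tag{17}$$
Both sides vanish in weight one. Let $\ell$ be a linear functional on $S$ of weight $n\ge2$ that kills $I_{\rm H}+S_+^2$. Define $\psi\in H$ by $\langle\psi,w\rangle=\ell(\operatorname{reg}w)$.

Then $\psi$ vanishes on shuffle products of nonempty words, so it is a Lie polynomial. It satisfies (3), because $\ell$ kills $I_{\rm H}$.

Reducing (2) modulo $S_+^2$ gives $\ell(Z^*(w))=\langle\psi_*,w\rangle$ for $w\in H^1$. By Theorem B, $\ell$ kills every generator of $I_{\rm R}$. It also kills $S_+^2$, so it kills $I_{\rm R}$. This proves (17).

*Equality of ideals.* Put
$$\mathcal A=S/(I_{\rm H}+I_1),\qquad\mathcal B=S/(I_{\rm R}+I_1),$$
and let $K$ be the kernel of the graded surjection $\mathcal A\to\mathcal B$. By Racinet's theorem $\mathcal B$ is a polynomial algebra, so this surjection has an algebra section. The section gives
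$$\mathcal A_+/\mathcal A_+^2\cong\mathcal B_+/\mathcal B_+^2\ \oplus\ K/\mathcal A_+K.$$
By (17), the projection onto the first summand is an isomorphism. Hence $K=\mathcal A_+K$. A nonzero homogeneous element of $K$ of least weight cannot lie in $\mathcal A_+K$. Therefore $K=0$. ∎

**Corollary.** *Let $N=1$.*

1. *The ideal $I_{\rm H}$ contains every relation among multiple zeta values if and only if $I_{\rm R}$ does. The same equivalence holds for motivic multiple zeta values.*
2. *The algebra defined by finite double shuffle and Hoffman's relation is a polynomial algebra. Its spectrum is Racinet's double shuffle scheme.*
3. *Finite double shuffle and Hoffman's relation imply all derivation relations. Together with duality, they imply all of Ohno's relations.*

*Proof.* Parts 1 and 2 follow from Theorem A and Racinet's theorem.

For part 3, let $\mathfrak d_m$ be the derivation with $\mathfrak d_mx=-\mathfrak d_my=x(x+y)^{m-1}y$. Let $\sigma_m$ add a total of $m$ to the entries of an index in all possible ways. Let $\tau$ be the anti-automorphism that exchanges $x$ and $y$.

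By [IKZ, Theorem 3], the ideal $I_{\rm R}$ contains $\mathfrak d_mw$ and $(\sigma_m-\tau\sigma_m\tau)w$ for every $m\ge1$ and $w\in H^0$. By Theorem A, so does $I_{\rm H}$. Modulo duality, the second family becomes $\sigma_mw=\sigma_m\tau w$, which is Ohno's relation. ∎
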